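\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\numberwithin{equation}{section}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\Oi}{\mathcal{O}_{\infty}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ot}{\otimes}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title[Classification of actions on the Razak-Jacelon algebra]
{Classification of strongly outer actions on the Razak-Jacelon algebra
and a local-global principle for $\Z$-stable actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a countable discrete amenable group. We prove that two strongly outer actions of
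$\Gamma$ on the Razak-Jacelon algebra $\W$ are cocycle conjugate if and only if they are
$KK^{\Gamma}$-equivalent. This is deduced from a local-global principle that needs no amenability,
nuclearity, simplicity or outerness: a $\Z$-stable action of a countable group on a separable stable
C$^*$-algebra is determined by its tensor products with $\W$ and with $\Oi$, together with the way
in which these two fit together.
\end{abstract}
\maketitle

\section{Introduction}

Among stably finite C$^*$-algebras, the Razak-Jacelon algebra $\W$ \cite{Ja} takes the place of the
Cuntz algebra $\mathcal{O}_2$. Nawata \cite{Na1} proved that all strongly outer actions of a countable
amenable group $\Gamma$ on simple separable nuclear monotracial C$^*$-algebras become cocycle
conjugate after tensoring with $\id_{\W}$. This singles out one action on $\W$ and leaves the problem
of classifying the others. There are uncountably many already for $\Gamma=\mathbb{Z}_2$
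(see \cite[Remark 8.3]{Na1}).

For Kirchberg algebras the corresponding problem was solved by Gabe and Szab\'o \cite{GS2}: the
invariant is equivariant $KK$-theory. For $\W$, Nawata has treated certain actions of finite abelian
groups \cite{Na3}, a class of torsion-free elementary amenable groups \cite{Na4}, $\W$-absorbing
actions of finite groups \cite{Na5} and single automorphisms \cite{Na6}. Very recently, Gardella
\cite{Ga} classified strongly outer amenable actions of groups with the Haagerup property on unital
stably finite classifiable C$^*$-algebras. His theorem does not cover stably projectionless algebras.

Our first result solves the problem for $\W$. It also gives the analog of Nawata's theorem for the
algebra $\Z_0$ of Gong and Lin \cite{GL}, the classifiable stably projectionless monotracial
C$^*$-algebra that is $KK$-equivalent to $\mathbb{C}$.

\begin{thmA} (Theorem \ref{thm:W}) \ \\
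Let $\Gamma$ be a countable discrete amenable group. \ \\
(i) Two strongly outer actions of $\Gamma$ on $\W$ are cocycle conjugate if and only if they are
$KK^{\Gamma}$-equivalent. \ \\
(ii) For strongly outer actions $\alpha$, $\beta$ of $\Gamma$ on simple separable nuclear monotracial
C$^*$-algebras, $\alpha\ot\id_{\Z_0}$ and $\beta\ot\id_{\Z_0}$ are cocycle conjugate if and only if
$\alpha$ and $\beta$ are $KK^{\Gamma}$-equivalent.
\end{thmA}

No universal coefficient theorem is assumed for the algebras or the crossed products. We obtain
Theorem A by gluing Nawata's theorem to the Gabe-Szab\'o theorem, and the gluing turns out to work for
arbitrary actions. Call an action $\alpha$ \textit{$\Z$-stable} if it is cocycle conjugate to
$\alpha\ot\id_{\Z}$, where $\Z$ is the Jiang-Su algebra. Let $B^{\flat}$ be the hereditary subalgebra
of $M(B\ot\W)$ generated by $B\ot 1$.

\begin{thmB} (Theorem \ref{thm:glue}) \ \\
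Let $\alpha$ and $\beta$ be $\Z$-stable actions of a countable discrete group on separable stable
C$^*$-algebras $A$ and $B$. They are cocycle conjugate if and only if there are cocycle conjugacies
$$
\Theta: A\ot\W\to B\ot\W \quad\text{and}\quad \Xi: A\ot\Oi\to B\ot\Oi
$$
such that $\Theta(A^{\flat})=B^{\flat}$ and the two resulting cocycle morphisms
$A\to B^{\flat}\ot\Oi$ are strongly asymptotically unitarily equivalent.
\end{thmB}

For outer actions of amenable groups on simple nuclear C$^*$-algebras, the last condition can be
replaced by an equation in $KK^{\Gamma}(A,B^{\flat})$ (Theorem \ref{thm:KK}). It plays the role of
the pairing between $K$-theory and traces. When a morphism is given in advance, no such condition is
needed.

\begin{thmC} (Theorem \ref{thm:local}) \ \\
Let $f$ be a cocycle morphism between actions of a countable discrete group on separable stable
C$^*$-algebras. Then $f\ot\id_{\Z}$ is approximately unitarily equivalent to a cocycle conjugacy if
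and only if both $f\ot\id_{\W}$ and $f\ot\id_{\Oi}$ are.
\end{thmC}

The closest earlier result is Schafhauser's $KK$-rigidity theorem \cite{Sc2} for unital simple
nuclear C$^*$-algebras without group actions (see also \cite{CDS}). The idea of assembling a
$\Z$-stable isomorphism from isomorphisms of other stabilizations is due to Winter \cite{Wi}, who used
UHF algebras. For nuclear algebras without group actions, the $\W$-stabilizations are classified in
\cite{OA}.

Our main tool is a trace preserving inclusion $\W\subset\Z$. The part of $\Z$ that is not covered by
$\W$ is so small that any number of copies of it fit inside $\W$. We solve a problem over $\W$, and
use the Fock representation of $\Oi$ to repair the solution on the remaining part. The annihilator of
$\W$ thus replaces the trace-kernel ideal in the method of Schafhauser \cite{Sc1} and of
\cite{CGSTW}, which is the model for Sections \ref{sec:ann} and \ref{sec:exist}. We also use ideas
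from the stable uniqueness theorems in \cite{DE} and \cite{GS1}, and the intertwining arguments in
\cite{Ro1}, \cite{G1} and \cite{Sz2}.

The sections are arranged as follows. Section \ref{sec:pre} fixes the language. In Section
\ref{sec:local} we prove Theorem C. Section \ref{sec:ann} studies the annihilator of $\W$, and
Section \ref{sec:exist} derives an existence theorem. Theorem B is proved in Section \ref{sec:glue}
and Theorem A in Section \ref{sec:main}.

\section{Preliminaries}\label{sec:pre}

Throughout, $\Gamma$ is a countable discrete group, and a \textit{$\Gamma$-algebra} is a
C$^*$-algebra with an action of $\Gamma$. Tensor products are minimal. The tensor factors $\Z$,
$\Z_0$, $\W$, $\Oi$, $\K$ and $B(H)$ carry the trivial action. A Hilbert $D$-module that is countably
generated and full has infinite multiple isomorphic to $\ell^2\ot D$ when $D$ is $\sigma$-unital; we
refer to this as Brown's theorem \cite{Br}.

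\subsection{Group actions}
For a $\Gamma$-algebra $A$, let $A_{\Gamma}:=\bigcup_{g}A\lambda_g$ be the set of homogeneous elements
of the reduced crossed product. Maps between such sets always preserve the degree $g$. A
\textit{morphism} $\varphi:A\to B$ is a map $A_{\Gamma}\to B_{\Gamma}$ that is linear in each degree
and preserves products and adjoints. It is automatically contractive.

A cocycle morphism $(\varphi,u)$ in the sense of \cite{Sz2} gives the morphism
$a\lambda_g\mapsto\varphi(a)u_g\lambda_g$. Every nondegenerate morphism $A\to M(B)$ has this form for
a unique cocycle $u$, and extends to $M(A)$. In particular, \textit{isomorphisms are the same as
cocycle conjugacies}.

We write $\varphi\approx_u\psi$ if there are unitaries $u_n\in M(B)$ with
$u_n\varphi(x)u_n^*\to\psi(x)$ for all $x\in A_{\Gamma}$. If this is achieved by a norm continuous
path of unitaries $(u_t)_{t\geq0}$ in $1+B$ with $u_0=1$, then $\varphi$ and $\psi$ are
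\textit{strongly asymptotically unitarily equivalent}. We call $\varphi$ \textit{approximately
invertible} if $\varphi\approx_u\Phi$ for an isomorphism $\Phi$.

Quasicentral approximate units can be chosen approximately $\Gamma$-invariant, within the convex hull
of a given approximate unit \cite[Lemma 1.4]{Kas}. They are then quasicentral for homogeneous elements
too.

\subsection{Sequence algebras and intertwining arguments}
Put $B_{\infty}:=\ell^{\infty}(B)/c_0(B)$. We use reindexing and diagonal arguments freely. For
separable $A$ and morphisms $\varphi,\psi:A\to B_{\infty}$, write $\varphi\sim\psi$ if there is a
contraction $v\in B_{\infty}$ with $v^*\varphi(\cdot)v=\psi$ and $v\psi(\cdot)v^*=\varphi$. Consider
the commutant of $(\varphi\oplus\psi)(A_{\Gamma})$ in $M_2(B_{\infty})$ modulo its annihilator. By
Connes' $2\times2$ matrix trick, $\varphi\sim\psi$ if and only if the two diagonal projections of this
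unital algebra are Murray-von Neumann equivalent (see \cite[Section 3]{G1}).

If $v$ is a contraction and $\chi:=v^*\varphi(\cdot)v$ is a morphism, then $\varphi(x)v=v\chi(x)$.
Hence $\varphi\sim\chi\oplus\chi'$ for the morphism $\chi':=(1-vv^*)\varphi$.

For a contraction $v$, put
$$
Y(v):=\begin{pmatrix}(1-vv^*)^{1/2}& v\\ -v^*&(1-v^*v)^{1/2}\end{pmatrix}.
$$
This is a unitary. It almost commutes with $a\oplus b$ whenever $av-vb$ and $a^*v-vb^*$ are small.

Suppose that $B$ is stable and that $\varphi,\psi$ take values in $B$. Then $\varphi\sim\psi$ is
equivalent to $\varphi\approx_u\psi$, and the unitaries can be taken in $1+B$. Indeed, two unitaries of
the form $Y(v)$ almost conjugate $\varphi\oplus0$ to $\psi\oplus0$, and suitable pairs of isometries in
$M(B)$ give isomorphisms $M_2(B)\to B$ that almost fix a given finite subset of the corner.
Consequently, for separable stable algebras, $\approx_u$ respects composition, and if two of $\varphi$,
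$\psi$, $\psi\circ\varphi$ are approximately invertible, then so is the third.

The next two lemmas are \cite[Proposition 2.3.5]{Ro1} and \cite[Theorem 4.3]{G1} in our language. See
\cite{Sz2} for other equivariant versions.

\begin{lem}\label{lem:onesided}
Let $A\subset B$ be an invariant subalgebra of a separable $\Gamma$-algebra. Suppose that for all
finite sets $F\subset A_{\Gamma}$, $G\subset B_{\Gamma}$ and $\ep>0$ there is a unitary $u\in M(B)$
with $\|[u,x]\|<\ep$ for $x\in F$ and $\mathrm{dist}(u^*xu,A_{\Gamma})<\ep$ for $x\in G$. Then the
inclusion is approximately invertible.
\end{lem}
\begin{proof}
Take dense sequences $(a_j)$ in $A_{\Gamma}$ and $(b_j)$ in $B_{\Gamma}$. Choose inductively unitaries
$u_n$ and $a_{n,j}\in A_{\Gamma}$ ($j\leq n$) such that
$\|\Ad(u_n^*\cdots u_1^*)(b_j)-a_{n,j}\|<2^{-n}$, and such that $u_n$ commutes within $2^{-n}$ with
$a_1,\dots,a_n$ and with all $a_{m,j}$ for $m<n$. Then $\Ad(u_1\cdots u_n)$ converges on $A_{\Gamma}$
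to an isometric morphism with dense range.
\end{proof}

A map $r:\mathbb{N}\to\mathbb{N}$ tending to infinity induces an endomorphism
$r^*:(b_n)_n\mapsto(b_{r(n)})_n$ of $B_{\infty}$.

\begin{lem}\label{lem:reindex}
Let $A$ be separable and $\psi:A\to B_{\infty}$ a morphism. Suppose that each $r^*\circ\psi$ is a
pointwise limit of conjugates of $\psi$ by unitaries in $1+B_{\infty}$. Then $\psi=\Ad(u)\circ\varphi$
for a morphism $\varphi:A\to B$ and a unitary $u\in(B^{\sim})_{\infty}$.
\end{lem}
\begin{proof}
Represent $\psi$ by maps $\psi_n$. Given a finite set and $\ep>0$, any two $\psi_m$, $\psi_n$ with
$m,n$ large are unitarily conjugate within $\ep$ on that set. Otherwise a sequence of bad pairs would
define a map $r$ violating the assumption. Thus suitable unitary conjugates of a subsequence converge
pointwise, and the limit $\varphi$ is as required.
\end{proof}

\subsection{The inclusion $\W\subset\Z$}
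The algebra $\W$ absorbs every simple separable nuclear monotracial C$^*$-algebra tensorially
\cite[Corollary 6.2]{Na2}, and the rank $d_{\tau}$ identifies its Cuntz semigroup with $[0,\infty]$.
The case of the trivial group in \cite[Corollary 6.4]{Na1} gives the following. \ \\
\ \\
(U) For each finite set $F\subset\W$ and $\ep>0$ there is $\delta>0$ such that every endomorphism
$\mu$ of $\W$ with $\tau\circ\mu\geq(1-\delta)\tau$ is within $\ep$ on $F$ of $\Ad(u)$ for some unitary
$u\in\W^{\sim}$. \ \\

Fix a trace preserving inclusion $\W\subset\Z$, which exists by \cite{Rob1}, and an approximate unit
$(e_k)$ of $\W$ with $e_{k+1}e_k=e_k$. A \textit{cut-off} is an element
$e=(e_{k(n)})_n\in\W_{\infty}$ with $k(n)\to\infty$.

\begin{lem}\label{lem:edge}
For each cut-off $e$ there are contractions $r_1,r_2,\ldots\in\W_{\infty}$ and $s\in\Z_{\infty}$ such
that
$$
\W r_m=0,\quad (1-e)r_m=0,\quad r_m^*r_l=0\ \ (m\neq l),\quad r_m^*r_ms=s,\quad s^*s(1-e)=1-e.
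$$
\end{lem}
\begin{proof}
The numbers $\delta_k:=\tau(1-e_k)$ are strictly positive and tend to $0$. Write $k=k(n)$, and let
$l=l(n)$ tend to infinity so slowly that $\delta_l/\delta_{k-2}\to\infty$. The hereditary subalgebra
$H_n\subset\W$ generated by $e_{k-1}-e_l$ has rank at least $\delta_l-\delta_{k-1}$, and it is
annihilated by $1-e_k$ and $e_{l-1}$. Hence, for large $n$, there are contractions
$r_{1,n},\dots,r_{M(n),n}\in H_n$ with orthogonal ranges, where $M(n)\to\infty$, and $c_n\in\W_+$ with
$r_{m,n}^*r_{m,n}c_n=c_n$ and
$$
d_{\tau}(c_n)>\delta_{k-2}\geq d_{\tau}(1-e_{k-1}).
$$
By strict comparison in $\Z$ \cite{Ro2}, there is $s_n\in\overline{c_n\Z}$ with
$s_n^*s_n=(1-2e_{k-1})_+$. This element acts as a unit on $1-e_k$. Put $r_m:=(r_{m,n})_n$ and
$s:=(s_n)_n$.
\end{proof}

\begin{lem}\label{lem:mu}
There are homomorphisms $\mu_k:\W\to\W\ot\W$, scaling the trace by factors that tend to $1$, such that
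$\mu_k(w)\to1\ot w$ strictly and $\|(1\ot w)\mu_k(w')-\mu_k(ww')\|\to0$ for all $w,w'\in\W$.
\end{lem}
\begin{proof}
Embed $\W$ in a UHF algebra $Q$, preserving the trace. By (U), there are isomorphisms
$\nu_n:Q\ot\W\to\W\ot\W$ that converge to the identity on $\W\ot\W$. Let $(p_k)$ be an approximate unit
of projections for $\overline{\W Q\W}$, and take contractions $w_k\in\W$ with $\|w_kp_k-p_k\|\to0$.
Choose $n(k)\to\infty$ so that $\nu_{n(k)}(w_k\ot w)-w_k\ot w\to0$ for all $w\in\W$. Put
$\mu_k(w):=\nu_{n(k)}(p_k\ot w)$.

The scaling factor is $\tau(p_k)\to1$. Strict convergence holds because $(p_k\ot w)c\to(1\ot w)c$ for
$c\in\W\ot\W$. Finally, $\mu_k(ww')-(w_k\ot w)\mu_k(w')\to0$. So both $(1\ot w)\mu_k(w'w'')$ and
$\mu_k(ww'w'')$ are asymptotic to $(w_k\ot ww')\mu_k(w'')$.
\end{proof}

\subsection{Cuntz pairs}
A \textit{row} over $D$ is a compact operator $\ell^2\ot D\to D$. A morphism $\chi:A\to D$
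\textit{dominates} a morphism $\sigma:A\to M(D\ot\K)$ if, for all $y\in D\ot\K$, finite
$G\subset A_{\Gamma}$ and $\ep>0$, there are finitely many rows $c_i$ over $D$ with
$$
\Big\|y^*\sigma(x)y-\sum_ic_i^*\chi(x)c_i\Big\|<\ep\qquad(x\in G\cup\{1\}).
$$
Here and below, every map sends $1$ to $1$. This is a version of weak containment \cite{GS1}. It is
enough to test $y$ in an approximate unit, so domination survives a nondegenerate enlargement of $D$
and tensoring with an identity map. The morphisms dominated by $\chi$ are closed under direct sums and
$\approx_u$.

A \textit{pair over $B$} consists of morphisms $\sigma_0:A\to M(B\ot\K(\mathbb{C}\oplus\ell^2))$ and
$\sigma_1:A\to M(B\ot\K(\ell^2))$ such that $\sigma_0(x)-0\oplus\sigma_1(x)\in(B\ot\K)_{\Gamma}$ for all
$x$. Let $B\subset D$ be an equivariant nondegenerate inclusion. We say that the pair
\textit{represents} $\chi:A\to D$ if $\chi$ dominates $\sigma_1$ and there are unitaries
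$z_n\in1+D\ot\K$ with $\Ad(z_n)\circ\sigma_0\to\chi\oplus\sigma_1$. It represents $\chi$
\textit{asymptotically} if, in addition, $(z_n)$ can be replaced by a norm continuous path
$(z_t)_{t\geq0}$ with $z_0=1$.

Let $\F=\mathbb{C}\Omega\oplus\F_1$ be the full Fock space over $\ell^2$, with vacuum vector $\Omega$.
The creation operators and their restrictions to $\F_1$ define unital representations $\pi_0$ and
$\pi_1$ of $\Oi$, and $\pi_0-0\oplus\pi_1$ has compact values (cf.\ \cite{Pi}). We write $\pi_i$ for
$\id\ot\pi_i$ too. For a unitary $u\in1+D\ot\Oi$, the unitary $z(u):=(1\oplus\pi_1(u))^*\pi_0(u)$
belongs to $1+D\ot\K(\F)$, and
\begin{equation}\label{eq:fock}
z(u)\,\pi_0(u^*(x\ot1)u)\,z(u)^*=x\oplus\pi_1(u^*(x\ot1)u)\qquad(x\in D_{\Gamma}).
\end{equation}

\section{Approximately invertible morphisms}\label{sec:local}

The goal of this section is Theorem C. We begin with a converse of Lemma \ref{lem:onesided} in which
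the unitaries are connected to $1$.

\begin{lem}\label{lem:connected}
Let $A\subset B$ be an equivariant nondegenerate inclusion of separable stable $\Gamma$-algebras, and
let $D$ be $\W$ or $\Oi$. Suppose that $A\ot D\subset B\ot D$ is approximately invertible. Then there
are self-adjoint elements $h_1,\dots,h_l\in(B\ot D)_{\infty}$ commuting with $(A\ot D^{\sim})_{\Gamma}$
such that $w:=e^{ih_1}\cdots e^{ih_l}$ satisfies
\begin{equation}\label{eq:into}
w^*(B\ot D)_{\Gamma}\,w\subset((A\ot D)_{\infty})_{\Gamma}.
\end{equation}
\end{lem}
\begin{proof}
Take an isomorphism $\Phi:A\ot D\to B\ot D$ and unitaries $u_n\in1+B\ot D$ such that
$\Phi_n:=\Ad(u_n)\circ\Phi$ converges to the inclusion. For $x\in(B\ot D)_{\Gamma}$, we have
$$
\Ad(u_mu_n^*)(x)=\Phi_m(\Phi_n^{-1}(x))\to\Phi_n^{-1}(x)\quad\text{as } m\to\infty.
$$
Hence $w_0:=(u_nu_{m(n)}^*)_n$ satisfies \eqref{eq:into} if $m(n)$ grows fast enough.

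The unitary $c:=(u_{m(n)}^*u_n)_n$ commutes with $(B\ot D)_{\Gamma}$. So it commutes with
$(u_{k(n)})_n$ if $k(n)\to\infty$ slowly enough. Then $d:=(u_nu_{k(n)}^*)_n$ commutes with
$(A\ot D)_{\Gamma}$, and $w_0=dcd^*$. The commutator $c^*dcd^*=c^*w_0$ still satisfies \eqref{eq:into}.

As $D\cong D\ot\Z$, there is a unital copy of $\Z$ in $M(B\ot D)_{\infty}$ commuting with $c$, $d$ and
$(A\ot D)_{\Gamma}$. Unital $\Z$-stable C$^*$-algebras are $K_1$-injective \cite{Ji}. Therefore
$c^*dcd^*=e^{ih_1'}\cdots e^{ih_l'}$ with self-adjoint $h_j'\in M(B\ot D)_{\infty}$ commuting with
$(A\ot D)_{\Gamma}$.

Let $(a_k)$ and $(d_k)$ be approximate units of $A$ and $D$. Put $f:=(a_{k'(n)}\ot d_{k'(n)})_n$, where
$k'(n)\to\infty$ so slowly that each $h_j'$ commutes with $f$ and with $f(A\ot D^{\sim})_{\Gamma}$. Then
$h_j:=fh_j'$ commutes with $(A\ot D^{\sim})_{\Gamma}$, and $w-c^*dcd^*$ annihilates $A\ot D$ on both
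sides. By nondegeneracy, $w$ satisfies \eqref{eq:into}.
\end{proof}

\begin{thm}\label{thm:local}
Let $f:A\to B$ be a morphism between separable stable $\Gamma$-algebras. Then $f\ot\id_{\Z}$ is
approximately invertible if and only if $f\ot\id_{\W}$ and $f\ot\id_{\Oi}$ are.
\end{thm}
\begin{proof}
Necessity is clear because $\W$ and $\Oi$ absorb $\Z$.

For sufficiency, note that $f$ is injective with full image. Since $A$ and $B$ are stable, Brown's
theorem gives a unitary module map $T:\overline{f(A)B}\to B$. The morphism $Tf(\cdot)T^*\sim f$ is
nondegenerate. After perturbing the action on $B$ by its cocycle, we may assume that $f$ is an
equivariant nondegenerate inclusion.

Let $F\subset A_{\Gamma}$ and $G\subset B_{\Gamma}$ be finite self-adjoint sets of contractions with
$F\subset G$, and let $\ep>0$. In this proof, $\approx$ denotes an error bounded by a universal function
of $\ep$ that tends to $0$ with $\ep$; the word ``almost'' has the same meaning. We shall find a unitary
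$u\in B^{\sim}\ot\Z$ that almost commutes with $F\ot1$, such that $u^*(G\ot1)u$ is almost contained in
$(A\ot\Z)_{\Gamma}$. This suffices. Indeed, we can apply it to $A\ot\Z\subset B\ot\Z$, use isomorphisms
$\Z\ot\Z\to\Z$ that almost fix a given finite subset of the first factor, and conclude by Lemma
\ref{lem:onesided}. We work in
$$
\mathfrak{A}:=(A^{\sim}\ot\Z\ot B(\F))_{\infty}\subset\mathfrak{B}:=(B^{\sim}\ot\Z\ot B(\F))_{\infty}.
$$

\textit{Step 1: the solution over $\Oi$.}
A late coordinate in Lemma \ref{lem:connected} gives a path of unitaries $(o_t)_{t\in[0,1]}$ in
$1+B\ot\Oi$ with $o_0=1$, such that each $o_t$ commutes with $F\ot1$ within $\ep$ and $o_1^*(G\ot1)o_1$
is within $\ep$ of $(A\ot\Oi)_{\Gamma}$. Put $z_t:=z(o_t)$ and $\sigma(x):=\pi_1(o_1^*(x\ot1)o_1)$.

For $x\in F$, we have $\sigma(x)\approx x\ot1$ and $[z_t,x\ot1]\approx0$. For $x\in G$, both $\sigma(x)$
and $z_1^*(x\oplus\sigma(x))z_1$ almost belong to $(A\ot B(\F))_{\Gamma}$, by \eqref{eq:fock}.

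\textit{Step 2: the solution over $\W$.}
Take a cut-off $e$ and elements $r_m$, $s$ as in Lemma \ref{lem:edge}. Let $S\subset\W_{\infty}$ be the
C$^*$-algebra generated by $e$ and the $r_m$. Apply Lemma \ref{lem:connected} to $\W$ and pass to a fast
subsequence. We obtain a unitary $w\in1+(B\ot\W)_{\infty}$ that commutes with $A_{\Gamma}\ot1$ and
$A_{\Gamma}\ot S$, and satisfies $w^*(B_{\Gamma}\ot S)w\subset\mathfrak{A}_{\Gamma}$.

Put $\rho:=\Ad(w^*)$. It fixes $(A\ot B(\F))_{\Gamma}$. Since $A$ contains an approximate unit of $B$,
\begin{equation}\label{eq:rho}
\rho(x)c=c\rho(x)=w^*(x\ot c)w\in\mathfrak{A}_{\Gamma}\qquad(x\in(B\ot B(\F))_{\Gamma},\ c\in S).
\end{equation}
Thus $h\ot x\mapsto h(e)\rho(x)$ defines a morphism $\Lambda$ from $C([0,1])\ot B\ot B(\F)$ to
$\mathfrak{B}$. Consider the unitaries
$$
z':=\Lambda(t\mapsto z_t)\quad\text{and}\quad y:=\rho(z_1)z'^*=\Lambda(t\mapsto z_1z_t^*).
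$$
We have $z'\in\mathfrak{A}$ by \eqref{eq:rho}, since $z_0=1$. Also, $y-1$ lies in the hereditary
subalgebra generated by $1-e$.

Put $R(x):=\rho(x)\oplus\sigma(x)$. For $x\in G$ we have $R(x)\approx\rho(x\oplus\sigma(x))$, so
$$
y^*R(x)y\approx z'\rho\big(z_1^*(x\oplus\sigma(x))z_1\big)z'^*
$$
almost belongs to $\mathfrak{A}_{\Gamma}$. For $x\in F$ we have $R(x)\approx x\ot1$ and
$[y,R(x)]\approx0$.

\textit{Step 3: removal of $\sigma$.}
Choose a positive contraction $k\in A\ot\K(\F_1)$ that almost commutes with $\sigma(G)$, such that
$1\oplus k$ almost acts as a unit on all $z_1z_t^*-1$. Put $c:=\pi_1(o_1)k\in B\ot\K(\F_1)$. Then
$c^*c=k^2$, and $(x\ot1)c\approx c\sigma(x)$ for $x\in G$.

Let $E_m:\F_1\to\mathbb{C}\Omega$ be the coordinate maps of an orthonormal basis, and put
$$
v:=\sum_m(r_m\ot E_m)\rho(c)s.
$$
The sum converges in norm, since $c\in B\ot\K(\F_1)$ and the $r_m$ have orthogonal ranges. By
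\eqref{eq:rho} and Lemma \ref{lem:edge},
$$
v\in\mathfrak{A},\qquad v^*v=k^2s^*s,\qquad (1-e)v=0,\qquad \rho(x)v\approx v\sigma(x)\quad(x\in G).
$$
So the unitary $Y:=Y(v)\in\mathfrak{A}$ almost commutes with $R(G)$. Since $v^*(1-e)=0$ and
$s^*s(1-e)=1-e$, the second rows of $Y(y-1)$ and $Y(y^*-1)$ are almost zero. Hence
$YyY^*\approx y'\oplus1$ for a unitary $y'\in(B^{\sim}\ot\Z)_{\infty}$. For $x\in G$, we get
$$
y'^*\rho(x)y'\oplus\sigma(x)\approx Yy^*R(x)yY^*.
$$
The right side almost belongs to $\mathfrak{A}_{\Gamma}$, and for $x\in F$ it almost equals $x\ot1$.
Since $y'^*\rho(x)y'$ lies in $((B\ot\Z)_{\infty})_{\Gamma}$, it almost belongs to
$((A\ot\Z)_{\infty})_{\Gamma}$. A late coordinate of $wy'$ is the required $u$.
\end{proof}

As a first consequence, equivariant $\W$-absorption can be characterized for all groups and algebras
(compare \cite[Theorem 8.1]{Na1}).

\begin{cor}
A $\Z$-stable action $\alpha$ on a separable stable C$^*$-algebra $A$ is cocycle conjugate to
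$\alpha\ot\id_{\W}$ if and only if $\alpha\ot\id_{\Oi}$ is cocycle conjugate to
$\alpha\ot\id_{\mathcal{O}_2}$.
\end{cor}
\begin{proof}
Necessity follows from $\W\ot\Oi\cong\W\ot\mathcal{O}_2$. Conversely, the inclusion
$A\ot\W\subset A\ot\Z$ is approximately invertible after tensoring with $\W$, by (U). The same holds
after tensoring with $\Oi$, because nonzero endomorphisms of $\mathcal{O}_2\ot\K$ are approximately
inner. Now apply the theorem.
\end{proof}

\section{The annihilator of $\W$}\label{sec:ann}

In this section and the next, $A$ and $B$ are separable stable $\Gamma$-algebras, and the action on $B$
is $\Z$-stable. Replacing $B$ by an isomorphic $\Gamma$-algebra, we assume that it has a tensor factor
$\Z$. Put
$$
E:=\{x\in\overline{B(B\ot\Z)_{\infty}B}\;|\;x(B\ot\W)+(B\ot\W)x\subset B\ot\W\}.
$$
Multiplication defines an equivariant homomorphism $q:E\to B^{\flat}$. Its kernel $N$ consists of the
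elements of $\overline{B(B\ot\Z)_{\infty}B}$ that annihilate $1\ot\W$ on both sides. Both $E$ and
$B^{\flat}$ contain $B$ nondegenerately, and $q$ is the identity on $B$. Each $r^*$ maps $E$ into itself
and satisfies $q\circ r^*=q$.

\begin{lem}\label{lem:lift}
The map $q$ is surjective. If $(y_t)_{t\in[0,1]}$ is a path of unitaries in $1+B^{\flat}\ot\K$ with
$y_0=1$, then $y_1$ lifts to a unitary $U\in1+E\ot\K$ such that
$\|[U,x]\|\leq\max_t\|[y_t,x]\|$ for all $x\in M(B\ot\K)_{\Gamma}$.
\end{lem}
\begin{proof}
Let $D\subset B^{\flat}$ be a separable invariant subalgebra containing $B$. Take an approximately
invariant approximate unit $(h_n)$ of $B\ot\W$ that is quasicentral for $D$. Then
$f\ot d\mapsto(f(h_n)d)_n$ defines an equivariant $B$-bimodular homomorphism $C_0((0,1],D)\to E$. Its
composition with $q$ is evaluation at $1$. This proves surjectivity. For the second claim, let $D$
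contain the entries of all $y_t-1$, and apply the homomorphism to the path.
\end{proof}

For the next two lemmas, let $\theta:A\to B^{\flat}$ be a morphism that dominates a morphism
$\sigma:A\to M(B\ot\K)\subset M(B^{\flat}\ot\K)$. A \textit{lift} of $\theta$ is any map
$\rho:A_{\Gamma}\to E_{\Gamma}$, not necessarily linear, with $q\circ\rho=\theta$.

\begin{lem}\label{lem:absorb}
Let $\rho$ be a lift of $\theta$, $y\in N\ot\K$ a contraction, $L\subset N_{\Gamma}$ a countable set,
$G\subset A_{\Gamma}$ a finite set and $\ep>0$. There is a row $v$ over $N$ such that $Lv=0$ and
$$
\|v^*\rho(x)v-y^*\sigma(x)y\|<\ep\qquad(x\in G\cup\{1\}).
$$
\end{lem}
\begin{proof}
Take a contraction $b\in B\ot\K$ with $by$ close to $y$. It is enough to approximate
$y^*b^*\sigma(x)by$. By domination, there are rows $c_1,\dots,c_p$ over $E$ such that
$$
\sum_ic_i^*\rho(x)c_i=b^*\sigma(x)b+n(x)+\delta(x)\qquad(x\in G\cup\{1\}),
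$$
where $n(x)\in(N\ot\K)_{\Gamma}$ and $\|\delta(x)\|<\ep$.

A sufficiently slow cut-off $e$ annihilates the entries of $y$, of each $n(x)$ and of each element of
$Lc_i$. Take $r_m$ and $s$ as in Lemma \ref{lem:edge}, and put $s_m:=r_ms$. Then
$$
s_my\in N\ot\K,\qquad s_m^*s_ly=\delta_{ml}y,\qquad n(x)s_m=0,\qquad Lc_is_m=0.
$$
The tensor factor $\Z$ of $B$ provides a unital copy $\Z'$ of $\Z$ in $M(B)_{\infty}$, fixed by
$\Gamma$, that commutes with $B$ and with all the elements above. Choose $\zeta_1,\dots,\zeta_p\in\Z'$
with $\zeta_i^*\zeta_j=\delta_{ij}\zeta$, where $\zeta\neq0$. By simplicity, there are
$t_1,\dots,t_l\in\Z'$ with $\sum_mt_m^*\zeta t_m=1$. Put
$$
T:=\sum_mt_ms_my\in N\ot\K\quad\text{and}\quad v:=\sum_ic_i\zeta_iT.
$$
Then $Lv=0$, $T^*\zeta T=y^*y$ and
$$
v^*\rho(x)v=y^*b^*\sigma(x)by+T^*\zeta^{1/2}\delta(x)\zeta^{1/2}T.
$$
The last term has norm less than $\ep$.
\end{proof}

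The next lemma removes the auxiliary summand $\sigma$. It does for us what the $KK$-uniqueness theorems
of \cite{CGSTW} and \cite{Sz3} do in the trace-kernel method. Let $p$ be the projection of
$\mathbb{C}\oplus\ell^2$ onto $\mathbb{C}$.

\begin{lem}\label{lem:compress}
Let $\rho_1,\rho_2$ be lifts of $\theta$, let $G\subset A_{\Gamma}$ and
$K\subset(N\ot\K(\mathbb{C}\oplus\ell^2))_{\Gamma}$ be finite sets, and let $\ep>0$. There is a unitary
$Y\in1+N\ot\K(\mathbb{C}\oplus\ell^2)$ such that, for $x\in G$, $k\in K$ and $i=1,2$,
$$
\|[Y,\rho_i(x)\oplus\sigma(x)]\|<\ep\quad\text{and}\quad\|YkY^*-pYkY^*p\|<\ep.
$$
\end{lem}
\begin{proof}
We may assume that $G$ and $K$ are self-adjoint. Choose a positive contraction $y\in N\ot\K(\ell^2)$
that almost commutes with $\sigma(G)$, such that $1\oplus y$ almost acts as a unit on $K$. Let $L$
consist of the entries of the elements of $K$ and of
$$
\rho_1(x)-\rho_2(x),\qquad\rho_i(x)^*-\rho_1(x^*),\qquad\rho_1(x)^*\rho_1(x)-\rho_1(x^*x)\qquad(x\in G).
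$$
Apply Lemma \ref{lem:absorb} to $\rho_1$, $y$, $L$ and $G\cup\{x^*x\;|\;x\in G\}$ with a small
tolerance. After a slight rescaling, $v$ is a contraction.

Expanding $(\rho_i(x)v-v\sigma(x))^*(\rho_i(x)v-v\sigma(x))$ shows that $\rho_i(x)v-v\sigma(x)$ is as
small as we like. The same holds for $\rho_i(x)^*v-v\sigma(x)^*$. So $Y:=Y(v)$ satisfies the first
inequality. The operator $v^*$ annihilates the first row of each $k\in K$, and $v^*v$ is close to $y^2$.
Hence $(1-p)Yk$ and $(1-p)Yk^*$ are small, which gives the second inequality.
\end{proof}

\section{Existence theorem}\label{sec:exist}

Fix an isomorphism $\mu:\W\to\W\ot\W$.

\begin{thm}\label{thm:exist}
Let $\Theta:A\ot\W\to B\ot\W$ be an isomorphism such that $\theta:=\Theta(\,\cdot\ot1)$ maps $A$ into
$B^{\flat}$. Suppose that a pair $(\sigma_0,\sigma_1)$ over $B$ represents $\theta$ asymptotically. Then
there is a morphism $\varphi:A\to B\ot\Z$ such that \ \\
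(i) $(\sigma_0,\sigma_1)$ represents $\varphi$, \ \\
(ii) $\varphi\ot\id_{\W}\approx_u(\Theta\ot\id_{\W})\circ(\id_A\ot\mu)$ as morphisms into
$B\ot\Z\ot\W$. \ \\
In particular, $\varphi\ot\id_{\W}$ is approximately invertible.
\end{thm}
\begin{proof}
The last assertion follows from (ii), by applying (U) to $\W\ot\W\subset\Z\ot\W$.

\textit{Step 1: construction of $\varphi$.}
Let $(z_t)$ be the given path, and put $\ep_k:=2^{-k}$. Take increasing finite sets
$G_k\subset A_{\Gamma}$ with dense union, and numbers $t_1<t_2<\cdots$ such that
$$
\|z_t\sigma_0(x)z_t^*-\theta(x)\oplus\sigma_1(x)\|<\ep_k/4\qquad(x\in G_k,\ t\geq t_k).
$$
Let $\mathcal{S}_k$ be the set of lifts $\rho$ of $\theta$ for which there is a unitary $U\in1+E\ot\K$
with
\begin{equation}\label{eq:Sk}
q(U)=z_{t_k}\quad\text{and}\quad\|U\sigma_0(x)U^*-\rho(x)\oplus\sigma_1(x)\|<\ep_k\quad(x\in G_k).
\end{equation}
This set is invariant under every $r^*$ and under conjugation by unitaries in $1+N$. It has three
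further properties.

(a) $\mathcal{S}_k\neq\emptyset$. Take any lift $\rho$, and a unitary lift $U$ of $z_{t_k}$ by Lemma
\ref{lem:lift}. For $x\in G_k$, the element $U\sigma_0(x)U^*-\rho(x)\oplus\sigma_1(x)$ of
$(E\ot\K)_{\Gamma}$ is within $\ep_k/4$ of some $n(x)\in(N\ot\K)_{\Gamma}$. Let $Y$ be given by Lemma
\ref{lem:compress} for the elements $n(x)$ and tolerance $\ep_k/4$. Then \eqref{eq:Sk} holds for $YU$
after we replace $\rho(x)$ by $\rho(x)+pYn(x)Y^*p$ for $x\in G_k$.

(b) $\mathcal{S}_{k+1}\subset\mathcal{S}_k$. The unitaries $z_{t_{k+1}}^*z_t$ with
$t\in[t_k,t_{k+1}]$ commute with $\sigma_0(G_k)$ within $\ep_k/2$. By Lemma \ref{lem:lift}, so does some
unitary lift $V$ of $z_{t_{k+1}}^*z_{t_k}$. Replace $U$ by $UV$.

(c) Any $\rho_1,\rho_2\in\mathcal{S}_k$ are conjugate within $2\ep_k$ on $G_k$ by a unitary in $1+N$.
Let $U_1,U_2$ be as in \eqref{eq:Sk}. Then $V:=U_2U_1^*$ lies in $1+N\ot\K$, and it conjugates
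$\rho_1\oplus\sigma_1$ to $\rho_2\oplus\sigma_1$ on $G_k$ with error strictly less than $2\ep_k$. Apply
Lemma \ref{lem:compress} to $V-1$ with a sufficiently small tolerance. Then $YVY^*$ is close to
$u\oplus1$ for a unitary $u\in1+N$, and $u$ is as required.

By (a), (b) and (c), we can choose $\rho_k\in\mathcal{S}_k$ with $\|\rho_{k+1}(x)-\rho_k(x)\|<2\ep_k$
for $x\in G_k$. The corresponding unitaries $U_k$ satisfy
\begin{equation}\label{eq:psi}
U_k\sigma_0(x)U_k^*\to\psi(x)\oplus\sigma_1(x),
\end{equation}
where $\psi(x):=\lim_k\rho_k(x)$ for $x\in\bigcup_kG_k$. By density, the left side converges for all
$x\in A_{\Gamma}$. This extends $\psi$ to a morphism $A\to E$ lifting $\theta$. Applying (c) to $\rho_k$
and $r^*\circ\rho_k$, we see that $\psi$ satisfies the assumption of Lemma \ref{lem:reindex}. So $\psi$
is unitarily equivalent to a morphism $\varphi:A\to B\ot\Z$.

\textit{Step 2: proof of} (i).
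Late coordinates in \eqref{eq:psi} give the required unitaries in $1+B\ot\Z\ot\K$. It remains to show
that $\varphi$ dominates $\sigma_1$.

Let $y\in B\ot\K$, and take rows $c_i$ over $E$ such that $\sum_ic_i^*\psi(x)c_i$ approximates
$y^*\sigma_1(x)y$ modulo $N\ot\K$. Take $w\in\W$ and $a_1,\dots,a_l\in\Z$ with $\sum_ma_m^*w^*wa_m=1$.
As $w$ annihilates $N$, the rows $c_iwa_m$ give the same approximation in norm. Hence $\psi$ dominates
$\sigma_1$, and passing to a late coordinate shows that $\varphi$ does.

\textit{Step 3: proof of} (ii).
Let $E'\supset N'$ be the algebras of Section \ref{sec:ann} for $B\ot\W$ in place of $B$. We regard them
as subalgebras of $(B\ot\Z\ot\W)_{\infty}$. Then $\psi_1:=\psi\ot\id_{\W}$ takes values in $E'$ and
lifts $\theta\ot\id_{\W}$. That is,
$$
\psi_1(x\ot w)c=(\Theta\ot\id)(x\ot1\ot w)c\qquad(c\in B\ot\W\ot\W).
$$
With $\mu_k$ as in Lemma \ref{lem:mu}, put
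$$
\psi_2:=\big((\Theta\ot\id)\circ(\id_A\ot\mu_{k(n)})\big)_n.
$$
If $k(n)\to\infty$ slowly enough, then $\psi_1(X)\psi_2(X')=\psi_2(XX')$ for
$X,X'\in(A\ot\W)_{\Gamma}$. Hence $\chi:=\psi_1-\psi_2$ is a morphism orthogonal to $\psi_2$. It takes
values in $N'$, because $\mu_k(w)\to1\ot w$ strictly. By (U), we have
$\psi_2\sim(\Theta\ot\id)\circ(\id_A\ot\mu)$. So it is enough to show $\psi_1\sim\psi_2$.

Fix $m\in\mathbb{N}$. Let $h$ be a late element of an approximate unit of $A\ot\W$, and let $k$ be
large. Put $y_0:=(U_k^*\ot1)p\chi(h)\in N'\ot\K$. By \eqref{eq:psi}, $y_0^*(\sigma_0\ot\id)(X)y_0$ is
close to $\chi(X)$ on a given finite set. Since $\theta$ dominates $\sigma_1$, it dominates
$\sigma_0\approx_u\theta\oplus\sigma_1$. So we can apply Lemma \ref{lem:absorb} with the lift $\psi_1$,
the morphism $(\sigma_0\ot\id)^{\oplus m}$, the element $y_0^{\oplus m}$, and $L$ dense in the image of
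$\chi$. The resulting row $v$ satisfies $v^*\psi_2(\cdot)v=v^*\psi_1(\cdot)v$. A diagonal argument now
gives a contraction $v$ with $v^*\psi_2(\cdot)v=\chi^{\oplus m}$. Hence there is a morphism $\chi_m$
such that
$$
\psi_2\sim\chi^{\oplus m}\oplus\chi_m\quad\text{and}\quad\psi_1\sim\chi^{\oplus(m+1)}\oplus\chi_m.
$$

Let a finite set of elementary tensors in $(A\ot\W)_{\Gamma}$ be given. By (U) and
$M_{m+1}(\W)\cong\W$, the maps $w\mapsto w^{\oplus(m+1)}$ and $w\mapsto w^{\oplus m}\oplus0$ are almost
conjugate on the relevant elements of $\W$ when $m$ is large, say by a unitary $u$. Multiply $1\ot u$ by
a late element of an approximate unit of $A\ot\W$, and apply $\chi$ entrywise. The resulting contraction
almost implements $\chi^{\oplus(m+1)}\sim\chi^{\oplus m}$ on the given set. Thus $\psi_1\sim\psi_2$
holds up to any tolerance on any finite set. A last diagonal argument shows that it holds exactly.
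\end{proof}

\section{Characterization of cocycle conjugacy}\label{sec:glue}

We now combine Theorems \ref{thm:local} and \ref{thm:exist}. The following lemma uses the familiar way
of passing from stable uniqueness to uniqueness in the properly infinite case.

\begin{lem}\label{lem:infinite}
Let $A$ and $D$ be separable, with $D$ stable. Let $\chi_1,\chi_2:A\to D$ be morphisms, each of which
commutes with a unital copy of $\Oi$ in $M(D)$. If one pair $(\sigma_0,\sigma_1)$ represents both, then
$\chi_1\approx_u\chi_2$.
\end{lem}
\begin{proof}
Fix a finite set. Take a unitary $V\in1+D\ot\K$ that almost conjugates $\chi_1\oplus\sigma_1$ to
$\chi_2\oplus\sigma_1$ on it. Take a positive contraction $y\in D\ot\K$ that almost commutes with
$\sigma_1$ on it, such that $1\oplus y$ almost acts as a unit on $V-1$.

Let $\chi$ be $\chi_1$ or $\chi_2$. Let $c_i$ be rows witnessing domination for $y$, and let $s_i$ be
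isometries with orthogonal ranges commuting with $\chi$. Put $v:=\sum_is_ic_i$. Then $v^*v$ is close to
$y^2$, and $\chi(x)v$ is close to $v\sigma_1(x)$, as in Lemma \ref{lem:compress}. With $T:=1\oplus v$,
the element $V':=1+T(V-1)T^*$ is almost unitary. Moreover,
$V'(\chi_1\oplus\chi)-(\chi_2\oplus\chi)V'$ is close to
$$
T\big(V(\chi_1\oplus\sigma_1)-(\chi_2\oplus\sigma_1)V\big)T^*,
$$
which is small. Hence $\chi_1\oplus\chi\sim\chi_2\oplus\chi$.

So the projections $P$, $Q$ in the $2\times2$ matrix trick satisfy
$P\oplus P\sim Q\oplus P\sim Q\oplus Q$. They are therefore full and have the same $K_0$-class. They are
also properly infinite, so they are equivalent by \cite{Cu}.
\end{proof}

\begin{thm}\label{thm:pair}
Let $A$ and $B$ be separable stable $\Gamma$-algebras with $\Z$-stable actions. Let
$\Theta:A\ot\W\to B\ot\W$ and $\Xi:A\ot\Oi\to B\ot\Oi$ be isomorphisms with
$\Theta(A^{\flat})=B^{\flat}$. Suppose that a pair over $B$ represents $\theta:=\Theta(\,\cdot\ot1)$
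asymptotically and represents $\xi:=\Xi(\,\cdot\ot1)$. Then $\varphi\ot\id_{\Z}$ is approximately
invertible, where $\varphi$ is given by Theorem \ref{thm:exist}. In particular, the two actions are
cocycle conjugate.
\end{thm}
\begin{proof}
By Theorem \ref{thm:exist}(i) and Lemma \ref{lem:infinite}, we have
$\varphi\ot1_{\Oi}\approx_u\xi\ot1_{\Z}$ in $B\ot\Z\ot\Oi$. Tensor both sides with $\id_{\Oi}$. The
factor embeddings of $\Oi$ into $\Oi\ot\Oi$ and into $\Z\ot\Oi$ are approximately invertible, and $\Xi$
is an isomorphism. Hence $\xi\ot1_{\Z}\ot\id_{\Oi}$ is approximately invertible, and then so is
$\varphi\ot\id_{\Oi}$. The same holds for $\varphi\ot\id_{\W}$ by Theorem \ref{thm:exist}. Now apply
Theorem \ref{thm:local}.
\end{proof}

\begin{thm}\label{thm:glue}
Two $\Z$-stable actions of $\Gamma$ on separable stable C$^*$-algebras $A$ and $B$ are cocycle conjugate
if and only if there are isomorphisms $\Theta:A\ot\W\to B\ot\W$ and $\Xi:A\ot\Oi\to B\ot\Oi$ such that
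$\Theta(A^{\flat})=B^{\flat}$ and $\xi,\ \theta\ot1:A\to B^{\flat}\ot\Oi$ are strongly asymptotically
unitarily equivalent.
\end{thm}
\begin{proof}
For necessity, tensor a cocycle conjugacy with $\id_{\W}$ and $\id_{\Oi}$.

For sufficiency, consider the pair $\sigma_i:=\pi_i\circ\xi$ over $B$. Let $B\subset D$ be
nondegenerate, let $\chi:A\to D$ be a morphism, and suppose that $u_n^*(\chi(x)\ot1)u_n\to\xi(x)$ for
unitaries $u_n\in1+D\ot\Oi$. By \eqref{eq:fock}, $\Ad(z(u_n))\circ\sigma_0\to\chi\oplus\sigma_1$. The
rows of $\pi_1(u_n)y$ show that $\chi$ dominates $\sigma_1$. So the pair represents $\chi$, and a path
$(u_t)$ with $u_0=1$ gives an asymptotic representation.

By assumption, the version with a path applies to $\chi=\theta$. The version with a sequence applies to
$\chi=\xi$ and $D=B\ot\Oi$, since the flip on $\Oi\ot\Oi$ is approximately inner. Theorem
\ref{thm:pair} finishes the proof.
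\end{proof}

\section{Actions of amenable groups}\label{sec:main}

From now on, $\Gamma$ is amenable. A \textit{cocycle representation} $(\sigma,u):A\to M(D)$ consists of
a homomorphism and a cocycle making it equivariant. We regard it as a unital morphism on $A^{\sim}$. Two
of them form a \textit{Cuntz pair} if they agree modulo $D$. For separable algebras, we use the
following results of Gabe and Szab\'o. \ \\
\ \\
(GS1) \cite{GS2}. Every $KK^{\Gamma}$-equivalence between outer actions on stable Kirchberg algebras is
induced by a cocycle conjugacy. \ \\
(GS2) \cite[Theorem 5.4]{GS1}. If an anchored Cuntz pair of cocycle representations $A\to M(D\ot\K)$ has
class $0$ in $KK^{\Gamma}(A,D)$, then its members become strongly asymptotically unitarily equivalent,
through unitaries in $1+D\ot\K$, after adding a suitable third cocycle representation. Any Cuntz pair
can be made anchored, without changing its class, by adding a Cuntz pair whose two homomorphisms are
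zero. \ \\
(GS3) \cite[Section 3]{GS1}. If a cocycle representation $\varpi:A\to M(D\ot\K)$ weakly contains
$\zeta$, then $\varpi^{\infty}\oplus\zeta$ is asymptotically unitarily equivalent to the infinite repeat
$\varpi^{\infty}$, through a norm continuous path of multiplier unitaries. \ \\

Weak containment is provided by the next lemma, a variant of an argument in \cite{GS2}.

\begin{lem}\label{lem:weak}
Let $A$ be a simple separable nuclear stable C$^*$-algebra with an outer action $\alpha$. Let
$\chi,\sigma:A\to M(D)$ be cocycle representations, with $\chi$ nondegenerate on $A$. For $y\in D$, the
map $y^*\sigma(\cdot)y$ is a pointwise limit on $(A^{\sim})_{\Gamma}$ of maps
$\sum_ic_i^*\chi(\cdot)c_i$ with $c_i\in D$.
\end{lem}
\begin{proof}
Let $\mathbb{E}$ be the canonical conditional expectation onto $A^{\sim}$. Let $\mathcal{C}$ be the set
of completely positive maps $\eta:A^{\sim}\to D$ for which $\eta\circ\mathbb{E}$ is such a limit. It is
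a closed operator convex cone in the sense of \cite[Definition 2.1]{G2}. Fix a pure state $\omega$ of
$A$. We claim that $\omega(\cdot)d^*d\in\mathcal{C}$ for all $d\in D$.

Let $G\subset(A^{\sim})_{\Gamma}$ be finite and $\delta>0$. By excision \cite{AAP}, there is $b\in A_+$
of norm one with $\|b(a-\omega(a))b\|<\delta$ for $a\in\mathbb{E}(G)$. By an observation of Sato
\cite[Proposition 3.3]{Na1}, there is a central sequence of positive contractions $b_n\in A$ with
$\|bb_n\|\to1$ and $\|b_n\alpha_g(b_n)\|\to0$ for every nontrivial $g$. For large $n$, the element
$h:=bb_n$ satisfies $\|h^*h\|>1/2$ and
$$
\|h^*(x-\omega(\mathbb{E}(x)))h\|<\delta\qquad(x\in G).
$$
Put $f:=(h^*h-1/2)_+\neq0$. By simplicity and nondegeneracy, $d^*d$ is close to a finite sum
$\sum_id_i^*\chi(fh^*hf)d_i$. Since $f^2\leq2fh^*hf$, the elements $c_i:=\chi(hf)d_i$ prove the claim.

The GNS representation of $\omega$ is faithful on $A^{\sim}$. Hence, for each nonzero
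$a\in A^{\sim}_+$, the elements $\eta(a)$ with $\eta\in\mathcal{C}$ generate $D$ as an ideal. The
Kirchberg-R\o rdam separation theorem \cite[Theorem 2.5]{G2} says that a completely positive map on a
nuclear C$^*$-algebra lies in $\mathcal{C}$ as soon as it sends each positive element into the
corresponding ideal. Thus $\mathcal{C}$ contains every completely positive map.

Now take a F\o lner set $K\subset\Gamma$ and a positive contraction $d\in D$ that almost fixes
$\sigma(\lambda_t)^*y$ for $t\in K$. Choose $c_i$ so that $\sum_ic_i^*\chi(\cdot)c_i$ approximates
$d\sigma(\mathbb{E}(\cdot))d$ on all $\lambda_s^*x\lambda_t$ with $s,t\in K$ and $x\in G$. Put
$$
C_i:=|K|^{-1/2}\sum_{t\in K}\chi(\lambda_t)c_i\sigma(\lambda_t)^*y\in D.
$$
For $x\in G$ of degree $g$, the sum $\sum_iC_i^*\chi(x)C_i$ is close to
$\frac{|K\cap gK|}{|K|}y^*\sigma(x)y$.
\end{proof}

For a nonseparable $\Gamma$-algebra $M$, we define $KK^{\Gamma}(A,M)$ as the inductive limit over the
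separable invariant subalgebras of $M$. Let $j_B:B\to B^{\flat}$ be the inclusion.

\begin{thm}\label{thm:KK}
Let $\alpha$ and $\beta$ be outer $\Z$-stable actions of a countable discrete amenable group $\Gamma$ on
simple separable nuclear stable C$^*$-algebras $A$ and $B$. They are cocycle conjugate if and only if
there are a cocycle conjugacy $\Theta:A\ot\W\to B\ot\W$ with $\Theta(A^{\flat})=B^{\flat}$ and an
invertible element $\kappa\in KK^{\Gamma}(A,B)$ such that
$$
(j_B)_*(\kappa)=[\Theta\circ j_A]\quad\text{in } KK^{\Gamma}(A,B^{\flat}).
$$
\end{thm}
\begin{proof}
Necessity is clear. For sufficiency, we check the assumptions of Theorem \ref{thm:pair}. By (GS1),
$\kappa$ is induced by an isomorphism $\Xi:A\ot\Oi\to B\ot\Oi$. Let $(g_0,g_1)$ be a Cuntz pair of
cocycle representations with class $\kappa$. Put $\varpi:=(\pi_0\circ\xi)^{\infty}$, which is a
nondegenerate cocycle representation over $B$.

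Let $(D,\chi)$ be either $(B\ot\Oi,\xi)$ or $(D,\theta)$, where $D\subset B^{\flat}$ is a separable
invariant subalgebra containing $B$ in which the assumed equation holds. In both cases, $\chi$ is
nondegenerate, say with cocycle $u$, and its class is the image of $\kappa$. So the Cuntz pair
$$
\big((0,u)\oplus g_0,\ (\chi,u)\oplus g_1\big)
$$
has class $0$. Apply (GS2). The summands added to the two sides are equal as morphisms on $A$. By Lemma
\ref{lem:weak} and (GS3), we can replace them by $\varpi$. Lemma \ref{lem:weak} also shows that $\chi$
dominates $g_1\oplus\varpi$. Therefore $(0\oplus g_0\oplus\varpi,\ g_1\oplus\varpi)$ represents both
$\theta$ and $\xi$ asymptotically.
\end{proof}

For strongly outer actions on $\W$, the equation takes place in the zero group. To see this, we use
commuting Rohlin towers as in \cite{HP}.

\begin{lem}\label{lem:vanish}
Let $\gamma$ be a strongly outer action of $\Gamma$ on $\W$, and let $C:=\W\ot\W$ with the action
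$\gamma\ot\id$. Then $KK^{\Gamma}_*((\W,\gamma),M(C))=0$.
\end{lem}
\begin{proof}
Write $A_0:=(\W,\gamma)$. First let $H$ be a finite subgroup of $\Gamma$. By
\cite[Corollary 8.2]{Na1}, the $H$-algebra $C$ is isomorphic to $U\ot\W$, where
$U=\bigotimes_{k}B(\ell^2H)$ carries the product of the regular representations. We identify the two. In
particular, $C$ is $KK^H$-contractible. Let $p_h^{(k)}$ ($h\in H$) be the diagonal projections in the
$k$-th factor.

Let $M_0\subset M(C)$ be a separable $H$-invariant subalgebra containing $C$, and put $Q_0:=M_0/C$.
Choose an approximate unit $(f_n)$ of $\W$ with $f_0=0$ and $f_{n+1}f_n=f_n$, such that
$\sum_n\|[m,1\ot f_n]\|<\infty$ for all $m$ in a countable dense subset of $M_0$. Note that
$m(1\ot f_n)\in C$. So if $k(n)$ increases fast enough, the strictly convergent sums
$$
x_{h,i}:=\sum_{n\equiv i\ (\mathrm{mod}\ 2)}p_h^{(k(n))}\ot(f_n-f_{n-1})\qquad(h\in H,\ i=0,1)
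$$
commute with $M_0$ modulo $C$. They are commuting positive elements with sum $1$, they are permuted by
$H$, and $x_{h,i}x_{h',i}=0$ for $h\neq h'$. Thus the inclusion $Q_0\subset M(C)/C$ factors
equivariantly through $Q_0\ot C(X)$, where $X$ is the complete bipartite graph on two copies of $H$.

The group $H$ acts freely on the vertices and edges of $X$, and
$KK_*^H(A_0,Q_0\ot C(H))\cong KK_*(\W,Q_0)=0$. Hence $KK^H_*(A_0,Q_0\ot C(X))=0$, and so
$KK^H_*(A_0,M(C)/C)=0$. The functor $KK^H(A_0,\cdot)$ is half-exact, because $A_0$ is nuclear and $H$ is
finite \cite{KS}. It follows that $KK^H_*(A_0,M(C))=0$.

Now consider the separable $\Gamma$-algebras $P$ with $KK_*^{\Gamma}(A_0\ot P,M(C))=0$. They form a
localizing subcategory of $KK^{\Gamma}$; for direct sums, note that countably many separable subalgebras
lie in a single one. By what we have shown and Frobenius reciprocity, it contains $C_0(\Gamma/H)$ for
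every finite subgroup $H$. For amenable $\Gamma$, the localizing subcategory generated by these algebras
contains $\mathbb{C}$. This is the Higson-Kasparov theorem \cite{HK} in the formulation of \cite{MN}.
\end{proof}

\begin{thm}\label{thm:W}
Let $\Gamma$ be a countable discrete amenable group. \ \\
(i) Two strongly outer actions of $\Gamma$ on $\W$ are cocycle conjugate if and only if they are
$KK^{\Gamma}$-equivalent. \ \\
(ii) For strongly outer actions $\alpha$, $\beta$ of $\Gamma$ on simple separable nuclear monotracial
C$^*$-algebras, $\alpha\ot\id_{\Z_0}$ and $\beta\ot\id_{\Z_0}$ are cocycle conjugate if and only if
$\alpha$ and $\beta$ are $KK^{\Gamma}$-equivalent.
\end{thm}
\begin{proof}
Necessity is clear, as $\Z_0$ is $KK$-equivalent to $\mathbb{C}$.

For sufficiency, let $A_0$ and $B_0$ be the two $\Gamma$-algebras that we wish to identify. They are
simple, nuclear, monotracial and stably projectionless. Their actions are $\Z$-stable, as is every action
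of a countable amenable group on a simple separable nuclear monotracial $\Z$-stable C$^*$-algebra
\cite{Sz1}. We shall use that countably generated Hilbert modules over such stably projectionless
algebras are classified by their rank \cite{Rob2}. Put $A:=A_0\ot\K$, $B:=B_0\ot\K$ and $C:=B_0\ot\W$.

By \cite[Corollary 8.2]{Na1}, there is an isomorphism $\Theta_0:A_0\ot\W\to C$ of $\Gamma$-algebras. The
corona algebra of $C\cong\W$ is simple \cite{Li}. Hence $\Theta_0(A_0\ot1)$ and $B_0\ot1$, which are not
contained in $C$, are full in $M(C)$. By Brown's theorem, the infinite multiples of the right ideals they
generate in $M(C)$ are isomorphic Hilbert modules. Both subalgebras act nondegenerately on $C$, so this
module isomorphism induces a unitary $T\in M(C\ot\K)$. Then
$\Theta:=\Ad(T)\circ(\Theta_0\ot\id_{\K})$ preserves the trace and satisfies
$\Theta(A^{\flat})=B^{\flat}$.

We claim that $[j_B]=0$ in $KK^{\Gamma}(B,B^{\flat})$. Since $B^{\flat}$ is a full invariant hereditary
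subalgebra of $M(C)\ot\K$, it is enough to show that $B_0\to M(C)$ has class $0$. In case (i), this is
Lemma \ref{lem:vanish}.

In case (ii), the map factors through the tensor product of an identity map with
$\Z_0\to M(\Z_0\ot\W)$. The trace is injective on $K_0(M(\Z_0\ot\W))$, by the classification of Hilbert
modules. It vanishes on $K_0(\Z_0)$ \cite{GL}. So $\Z_0\to M(\Z_0\ot\W)$ is zero on $K_0$, and it has
class $0$ because $\Z_0$ is $KK$-equivalent to $\mathbb{C}$. This proves the claim.

By symmetry, $[j_A]=0$. Hence both sides of the equation in Theorem \ref{thm:KK} vanish for any
$KK^{\Gamma}$-equivalence $\kappa$. Its proof and Theorem \ref{thm:pair} give an isomorphism
$$
\Phi:A_0\ot\Z\ot\K\to B_0\ot\Z\ot\Z\ot\K
$$
of $\Gamma$-algebras, which preserves the trace by Theorem \ref{thm:exist}(ii). The right ideals
generated by $\Phi(A_0\ot\Z\ot e_{11})$ and by $B_0\ot\Z\ot\Z\ot e_{11}$ both have rank $1$. So there is
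a unitary module map $S$ between them. Then $S\Phi(\cdot)S^*$ is an isomorphism from $A_0\ot\Z$ onto
$B_0\ot\Z\ot\Z$. Since both actions are $\Z$-stable, they are cocycle conjugate.
\end{proof}

\begin{rem}
(1) By (GS1), part (i) says that a strongly outer action $\gamma$ on $\W$ is determined by the action
$\gamma\ot\id_{\Oi}$ on $\mathcal{O}_2\ot\K$. If $\Gamma$ is torsion-free, then every action on $\W$ is
$KK^{\Gamma}$-contractible by \cite{HK} and \cite{MN}. So the uniqueness theorem of \cite{Na4} holds for
all torsion-free amenable groups. \ \\
(2) Theorem \ref{thm:KK} applies to outer actions that are not strongly outer, and to arbitrary trace
cones. In that generality, the action $\alpha\ot\id_{\W}$ is part of the invariant, and we do not
classify it here. For finite groups acting on $\W$, this has been done in \cite{Na5}. We also do not
determine the range of the invariant in Theorem \ref{thm:W}.
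\end{rem}

\end{document}
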